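\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Absence of condensation for the twisted Laplacian]{Absence of Bose--Einstein condensation for the twisted Laplacian with interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
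\subjclass[2020]{Primary 82B10, Secondary 81V70, 35Q40}
\keywords{Twisted Laplacian, Bose--Einstein condensation, off-diagonal long range order, magnetic translations}

\begin{abstract}
We prove that a three dimensional Bose gas with short range interaction, placed in a uniform magnetic field, does not condense at any density and any positive temperature. For both bosons and fermions, correlations of charged observables decay at least like a power of the distance. In the plane they decay faster than every power. The state is not assumed to be translation invariant, so vortex lattices are included. The proof localizes two first order operators that commute with the twisted Laplacian.
\end{abstract}

\maketitle

\section{Introduction}

The free Bose gas in a bounded open set $\Omega\subset\R^3$, at inverse temperature $\beta$ and chemical potential $\mu$, has the one particle density matrix
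$$\gamma=\big(e^{\beta(-\Delta-\mu)}-1\big)^{-1}.$$
The eigenvalues of $\gamma$ are mean occupation numbers. If $\Omega$ is a large cube and the density exceeds a critical value, the largest of them is proportional to the volume. This is Bose--Einstein condensation.

More generally, let $H$ be a Hamiltonian on the bosonic or fermionic Fock space $\FF$ over $L^2(\Omega;\C^\nu)$, where $\nu$ is the number of spin states. We include the chemical potential in $H$. The Gibbs state and its one particle density matrix are given by
\begin{equation}\label{gibbs}
\langle O\rangle=Z^{-1}\Tr(Oe^{-\beta H}),\qquad (g,\gamma f)=\langle a^*(f)a(g)\rangle,
\end{equation}
where $Z=\Tr e^{-\beta H}$ and $a^*,a$ are the creation and annihilation operators. Following Penrose and Onsager \cite{PO}, one speaks of condensation when $\|\gamma\|$ is of the order of $|\Omega|$. If $\langle a^*(f)a(g)\rangle$, or the corresponding correlation of pairs of fermions, fails to decay as the supports of $f$ and $g$ separate, one speaks of off-diagonal long range order \cite{Ya}.

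Our subject is a gas in a uniform magnetic field or, equivalently, a rotating gas whose centrifugal force is compensated. For $x\in\R^3$ write $z=x_1+ix_2$ and
$$P=-i\nabla-A,\qquad A(x)=\tfrac12(x_2,-x_1,0).$$
Any nonzero uniform field is brought to this form by a rotation and a change of scale. The kinetic energy is $P^2=\LL-\partial_3^2$, where
$$\LL=P_1^2+P_2^2=-\partial_1^2-\partial_2^2+\tfrac14|z|^2-i(x_1\partial_2-x_2\partial_1)$$
is the twisted Laplacian on $\C$. We also treat dimension $d=2$, for which $x_3$ and all terms involving it are to be deleted.

Schafroth \cite{Sc} found that the ideal gas does not condense in a uniform field, however weak; see \cite{AC} for a rigorous treatment. Briet, Cornean and Zagrebnov \cite{BCZ} showed that a suitable periodic potential restores condensation. This makes the interacting gas a delicate case, because in mean field theory it creates a periodic structure by itself, the Abrikosov vortex lattice (see \cite{AR}, \cite{DS} for recent results on its optimality). Sewell \cite{Se} and Nieh, Su and Zhao \cite{NSZ} showed that off-diagonal long range order excludes a uniform field, but they assume a state invariant under magnetic translations, which a vortex lattice is not. Computations of Maki and Takayama \cite{MT} and Moore \cite{Mo} in the harmonic approximation indicate that thermal vibrations of the lattice destroy the order even in three dimensions. See \cite{SHM}, \cite{Ba} for rotating gases. To our knowledge this prediction has not been proved for a gas with a short range interaction. We prove it here.

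We consider $H=\bigoplus_N H_N$, with
\begin{equation}\label{ham}
H_N=\sum_{j=1}^N\big((P^j)^2+U(x^j)\big)+\sum_{i<j}V(x^i-x^j)
\end{equation}
and Dirichlet conditions on a bounded open set $\Omega\subset\R^d$. Here $P^j$ acts on the position $x^j$ of the $j$th particle. The potential $U$, which contains the chemical potential, is real and bounded, and $U\ge-\mu_0$.

Divide $\R^d$ into the unit cubes $Q$ of the integer grid, called cells, and let $n_Q$ be the number of particles in $Q$. We assume that $V\in C^2(\R^d)$ is real, even, zero for $|x|\ge r_0$, and superstable in the sense of Ruelle \cite{Ru}. This means that for some $v_1>0$, $v_2\ge0$ and all configurations,
\begin{equation}\label{ss}
\sum_{i<j}V(x^i-x^j)\ge\sum_Q(v_1n_Q^2-v_2n_Q).
\end{equation}
Every $V\ge0$ with $V(0)>0$ satisfies \eqref{ss}, and so do many potentials with an attractive part. No smallness is required.

The theorems of Hohenberg \cite{Ho} and Mermin and Wagner \cite{MW} rest on the following heuristic. Multiplying the wave function of each particle by $e^{i\varphi}$ costs an energy of order $\int|\nabla\varphi|^2$. In the plane this cost can be made small with $\varphi=1$ near a point and $\varphi=0$ far away, so the phase at that point is undetermined. In $\R^3$ it cannot.

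Our way around this comes from Ratnakumar and Sohani \cite{RS}. They solved the nonlinear Schr\"odinger equation for $\LL$ by working with the operators
\begin{equation}\label{LM}
L=\partial_1+\tfrac i2x_2,\qquad M=\partial_2-\tfrac i2x_1,
\end{equation}
which commute with $\LL$ and are compatible with gauge invariant nonlinearities. These operators are equally compatible with a pair interaction. They generate translations combined with phases linear in $z$. So a linear phase costs nothing, provided the gas is displaced at the same time. By localizing $L$ and $M$ we lower the cost of a general phase to the order of
$$\int|\nabla_z^2\varphi|^2+|\partial_3\varphi|^2 .$$
This integral is invariant under $(z,x_3)\mapsto(\lambda z,\lambda^2x_3)$, just as the Dirichlet integral is invariant under dilations of the plane.

Two difficulties remain. First, the complex rotations by which McBryan and Spencer \cite{MS} and Koma and Tasaki \cite{KT} obtain power laws for planar lattice models are not available, since our transformations move the particles and $V$ is not analytic. We use instead many separated shells, differentiate once in the angle attached to each shell, and apply Cauchy's formula to the linearized perturbation. Second, the cost is proportional to the local energy of the gas, which is an unbounded operator. We control it at all densities in Theorem \ref{local}.

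Several of our tools have a history. Hohenberg's argument for the continuum Bose gas was made rigorous in \cite{BM}. Kapustin and Spodyneiko \cite{KS} showed that dipole conservation raises the critical dimension in theorems of Mermin--Wagner type, and the analogy between dipole symmetry and magnetic translations is used in effective theories of vortex lattices \cite{DMNS}. The localized operators are the prequantum operators of Kostant \cite{Ko}. For arguments based on a second order estimate of the energy, and for power laws with non-analytic classical interactions, see \cite{FP}, \cite{ISV}.

To state the results, put
$$\BB_R(x_0)=\{x_0+x:\ |z|<R,\ |x_3|<R^2\}.$$
We assume that $R\ge1$ and that $U$ varies slowly across the field in this region:
\begin{equation}\label{slow}
\begin{gathered}
\BB_R(x_0)\subset\Omega,\qquad U\in C^2(\BB_R(x_0)),\\
R|\nabla_zU|+R^2|\nabla_z^2U|\le\mu_0\quad\text{on }\BB_R(x_0).
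\end{gathered}
\end{equation}
Fix $\beta_0>0$ and $r\ge1$. Positive constants $C,c$ depend only on $V,\nu,\mu_0,\beta_0,r$, unless otherwise stated. For a one particle unitary $u$, let $\Gamma(u)$ act as $u^{\otimes N}$ on $N$ particles.

\begin{Definition}\label{charge}
Let $q\in\mathbb Z$. A bounded operator $O$ on $\FF$ has \emph{charge $q$ relative to $\BB_R(x_0)$} if $\Gamma(u)O\Gamma(u)^*=e^{iq\theta}O$ for every $\theta\in\R$ and every unitary $u$ such that $uf=e^{i\theta}f$ for $f$ supported in $\{|x-x_0|\le r\}$ and $uf=f$ for $f$ vanishing on $\BB_R(x_0)$.
\end{Definition}

An example is a bounded operator that creates $q$ particles near $x_0$, multiplied by any bounded function of the fields outside $\BB_R(x_0)$. For fermions, the pair correlation $a^*(f_1)a^*(f_2)a(g_2)a(g_1)$, with $f_1,f_2$ near $x_0$ and $g_1,g_2$ outside, has charge $2$.

\begin{Theorem}[Decay of correlations]\label{thm1}
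Let the particles be bosons or fermions, let $\beta\ge\beta_0$, and assume \eqref{slow}. If $O$ has nonzero charge relative to $\BB_R(x_0)$, then $|\langle O\rangle|\le C\|O\|\,\delta(R)$, where
$$\delta(R)=R^{-c/\beta}\quad(d=3),\qquad \delta(R)=\exp\big(-c(R^2/\beta)^{1/3}\big)\quad(d=2).$$
\end{Theorem}

\begin{Theorem}[Absence of condensation]\label{thm2}
Let the particles be bosons and let $\beta\ge\beta_0$.

\textup{(i)} Assume \eqref{slow} with $x_0$ the centre of a cell $Q$. If the cell $Q'$ does not meet $\BB_R(x_0)$, then $\|1_{Q'}\gamma1_Q\|\le C\delta(R)^{1/3}$.

\textup{(ii)} Let $\Omega=(0,\Lambda)^3$ with $\Lambda\in\mathbb N$, let $|U|\le\mu_0$, and let $U$ be constant at distance more than $\sqrt\Lambda$ from $\partial\Omega$. Then
$$\|\gamma\|\le C|\Omega|^{1-c/\beta}.$$
The same bound holds in the canonical Gibbs state with $N\le\rho|\Omega|$ particles, with $C$ and $c$ depending also on $\rho$.
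\end{Theorem}

\begin{Remark}
Outside $\BB_R(x_0)$ the domain and the potential are essentially arbitrary, and may be chosen to pin a vortex lattice. Inside, \eqref{slow} allows wide traps and layered potentials depending on $x_3$. For $d=2$, the theorems exclude even the algebraic order of a Kosterlitz--Thouless phase. For $d=3$, the harmonic approximation predicts a power law with exponent proportional to the temperature, as in Theorem \ref{thm1}; we prove no lower bound. Ground states, hard cores, Coulomb interactions and self-generated magnetic fields are not covered.
\end{Remark}

Section \ref{sec2} discusses the Gibbs states and bounds their local energy. In Section \ref{sec3} we localize $L$ and $M$ and estimate the resulting deformations of $H$. The two theorems are proved in Section \ref{sec4}. A lemma on traces is postponed to the Appendix.

\section{Gibbs states for the twisted Laplacian}\label{sec2}

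The form domain $\DD_N$ of $H_N$ consists of the symmetric, respectively antisymmetric, functions in $H^1_0(\Omega^N)$. Spin variables are suppressed and are summed in all integrals. We denote an operator and its quadratic form by the same letter, and put
$$T(\psi)=\sum_j\|P^j\psi\|^2,\qquad K_Q(\psi)=\sum_j\|1_Q(x^j)P^j\psi\|^2+\|n_Q\psi\|^2 .$$
The Dirichlet realization of $P^2$ has an orthonormal basis of eigenfunctions $e_l$, with eigenvalues $\lambda_l\ge0$. By the diamagnetic inequality \cite{AHS}, \cite{Si}, its heat kernel is bounded in modulus by that of $\R^d$. Hence for bounded $\chi\ge0$ and $\tau>0$,
\begin{equation}\label{heat}
\sum_le^{-\tau\lambda_l}\|\chi^{1/2}e_l\|^2\le\nu(4\pi\tau)^{-d/2}\int_\Omega\chi .
\end{equation}

\begin{Definition}
A family $\eps=(\eps_Q)$ is \emph{admissible} if $0\le\eps_Q\le\eps_*$ for all $Q$, where $\eps_*=\min\{1/2,v_1/12\}$. We then put
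$$H_\eps=H-\sum_Q\eps_QK_Q,\qquad Z_\eps=\Tr e^{-\beta H_\eps},$$
and write $\langle\cdot\rangle_\eps$ for the Gibbs state of $H_\eps$.
\end{Definition}

By \eqref{ss}, $H_\eps\ge\frac12T+c_\Omega N^2-CN$ with $c_\Omega>0$. Together with \eqref{heat}, this shows that $Z_\eps$ is finite for every $\beta>0$, and that $N^k$ and $N^kT$ have finite expectations for all $k$. These facts justify the rearrangements of series below.

For the canonical ensemble we shall need one more observation. Theorem \ref{local}, Proposition \ref{key} and Theorem \ref{thm1} hold, with the same proofs and constants, if all traces are restricted to particle numbers not exceeding a given $N_1$.

We begin with a weighted form of \eqref{ss}. Fix the centre $x_*$ of a cell and let $\chi(x)=e^{-\vartheta|x-x_*|}$, where $0<\vartheta\le1$. Let $\chi_Q$ be the value of $\chi$ at the centre of $Q$. Then $|\nabla\chi|\le\chi$, and $\chi_Q/3\le\chi\le3\chi_Q$ on $Q$.

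\begin{Lemma}\label{wss}
There is a choice of $\vartheta$, depending only on $V$, such that
$$\sum_{i<j}\big(\chi(x^i)+\chi(x^j)\big)V(x^i-x^j)\ge\sum_Q\chi_Q(v_1n_Q^2-2v_2n_Q).$$
\end{Lemma}

\begin{proof}
Let $Q_j$ be the cell of $x^j$, and let $m_{ij}=\min\{\chi_{Q_i},\chi_{Q_j}\}$. Apply \eqref{ss} to the particles lying in cells with $\chi_Q>t$, and integrate over $t>0$. This gives
$$\sum_{i<j}2m_{ij}V(x^i-x^j)\ge2\sum_Q\chi_Q(v_1n_Q^2-v_2n_Q).$$
If $|x^i-x^j|\le r_0$, then $|\chi(x^i)+\chi(x^j)-2m_{ij}|\le C\vartheta m_{ij}$. Each cell interacts with a bounded number of cells, and $2n_Qn_{Q'}\le n_Q^2+n_{Q'}^2$. So the total error is at most $C\vartheta\sum_Q\chi_Qn_Q^2$. Choose $C\vartheta\le v_1$.
\end{proof}

\begin{Theorem}\label{local}
There is a constant $C_1$ such that, for all admissible $\eps$, all $\beta\ge\beta_0$ and all cells $Q$,
\begin{align}
\langle K_Q\rangle_\eps&\le C_1,\label{loc1}\\
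Z_\eps&\le Z\exp\Big(C_1\beta\sum_Q\eps_Q\Big).\label{loc2}
\end{align}
\end{Theorem}

\begin{proof}
Let $\psi_\alpha$ be an orthonormal basis of eigenvectors of $H_\eps$ with definite particle numbers. Denote the eigenvalues by $E_\alpha$ and put $\pi_\alpha=e^{-\beta E_\alpha}/Z_\eps$. For $\sigma\ge0$,
$$\beta(E_\alpha-E_{\alpha'})=\log\frac{\pi_{\alpha'}}{\pi_\alpha}\le\sigma-1+e^{-\sigma}\frac{\pi_{\alpha'}}{\pi_\alpha}.$$
Multiply by $\pi_\alpha|(\psi_{\alpha'},a(f)\psi_\alpha)|^2$ and sum over $\alpha,\alpha'$. For both statistics $a(f)a^*(f)\le\|f\|^2+a^*(f)a(f)$, so we obtain
\begin{equation}\label{eeb}
\beta\sum_\alpha\pi_\alpha\Big(E_\alpha\|a(f)\psi_\alpha\|^2-H_\eps(a(f)\psi_\alpha)\Big)\le\sigma\langle a^*(f)a(f)\rangle_\eps+e^{-\sigma}\|f\|^2 .
\end{equation}
This is a form of the energy--entropy balance inequality \cite{FV}. We use it with $f=f_l=\chi^{1/2}e_l$ and $\sigma=\beta\lambda_l/16$, and sum over $l$.

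To evaluate the sums, write $\chi^j=\chi(x^j)$ and $N_\chi=\sum_j\chi^j$, and let $\eps^j=\eps_Q$ when $x^j\in Q$. Let
$$W=\sum_jU(x^j)+\sum_{i<j}V(x^i-x^j)-\sum_Q\eps_Qn_Q^2,$$
and let $W^j$ be the same function of the configuration with $x^j$ deleted. Parseval's identity in the variable of the removed particle gives, for $\psi\in\DD_N$,
\begin{align*}
\sum_l\|a(f_l)\psi\|^2&=(\psi,N_\chi\psi),\\
\sum_l\lambda_l\|a(f_l)\psi\|^2&=\sum_j\big\|P^j\big((\chi^j)^{1/2}\psi\big)\big\|^2,\\
\sum_lH_\eps(a(f_l)\psi)&=\sum_j\int\chi^j\Big(\sum_{i\ne j}(1-\eps^i)|P^i\psi|^2+W^j|\psi|^2\Big).
\end{align*}
For $\psi=\psi_\alpha$ we have $N_\chi\psi\in\DD_N$, and therefore $E_\alpha(\psi,N_\chi\psi)=\re H_\eps(N_\chi\psi,\psi)$. Hence the bracket in \eqref{eeb}, summed over $l$, equals
$$\sum_j\int(1-\eps^j)\re\big(\overline{P^j(\chi^j\psi)}\cdot P^j\psi\big)+\sum_j\int\chi^j(W-W^j)|\psi|^2 .$$

Since $|\nabla\chi|\le\chi$ and $\eps^j\le\frac12$, the first integrand is at least $\frac14\chi^j|P^j\psi|^2-\frac12\chi^j|\psi|^2$. Also
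$$\big|P^j\big((\chi^j)^{1/2}\psi\big)\big|^2\le2\chi^j|P^j\psi|^2+\tfrac12\chi^j|\psi|^2.$$
By Lemma \ref{wss}, $U\ge-\mu_0$ and $6\eps_*\le v_1/2$,
$$\sum_j\chi^j(W-W^j)\ge\sum_Q\chi_Q\Big(\frac{v_1}2n_Q^2-Cn_Q\Big).$$
Put $T_\chi(\psi)=\sum_j\int\chi^j|P^j\psi|^2$. Dividing the sum of the inequalities \eqref{eeb} by $\beta$ and using \eqref{heat}, we arrive at
$$\frac18\langle T_\chi\rangle_\eps+\frac{v_1}2\sum_Q\chi_Q\langle n_Q^2\rangle_\eps\le C\sum_Q\chi_Q\langle n_Q\rangle_\eps+C\beta^{-1-d/2}\int_{\R^d}\chi .$$
Now use $Cn_Q\le\frac{v_1}4n_Q^2+C'$ and $\sum_Q\chi_Q+\int\chi\le C$. This proves \eqref{loc1} for the cell centred at $x_*$, which was arbitrary.

Finally, two applications of Jensen's inequality give
$$Z\ge\sum_\alpha e^{-\beta H(\psi_\alpha)}\ge Z_\eps\exp\Big(-\beta\sum_Q\eps_Q\langle K_Q\rangle_\eps\Big),$$
and \eqref{loc2} follows.
\end{proof}

\section{Some auxiliary deformation estimates}\label{sec3}

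The operators \eqref{LM} satisfy $-iL=x_2+P_1$ and $iM=x_1-P_2$. They are the cases $\varphi=x_2$ and $\varphi=x_1$ of the following construction.

\begin{Definition}
For a real smooth function $\varphi$, let
$$\xi=(\partial_2\varphi,-\partial_1\varphi,0),\qquad g_\varphi=\varphi+\xi\cdot P .$$
\end{Definition}

From now on we assume \eqref{slow}, write $\BB=\BB_R(x_0)$, and take $\varphi\in C_c^\infty(\BB)$. The flow $\Phi_s$ of $\xi$ preserves volume and fixes every point outside $\supp\nabla\varphi$. The unitary group $u_s=e^{isg_\varphi}$ is given by
\begin{equation}\label{group}
u_sf=\exp\Big(i\int_0^s(\varphi-\xi\cdot A)\circ\Phi_t\,dt\Big)\,f\circ\Phi_s .
\end{equation}
It preserves $H^1_0(\Omega)$, and $u_{-s}mu_s=m\circ\Phi_{-s}$ for every multiplication operator $m$. On an open set where $\varphi$ is constant, $u_s$ is multiplication by $e^{is\varphi}$.

The next lemma is the local version of the fact that $L$ and $M$ commute with $\LL$. Its point is that $\partial_1\varphi$ and $\partial_2\varphi$ drop out of the commutator.

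\begin{Lemma}\label{comm}
Let $\Xi$ be the matrix with entries $\Xi_{jk}=\partial_j\xi_k$, and let $\mathbf e=(0,0,1)$. Then
$$i[P,g_\varphi]=\Xi P+(\partial_3\varphi)\mathbf e .$$
Moreover $u_{-s}Pu_s=F_sP+b_s$, where the matrix $F_s(x)$ and the vector $b_s(x)$ solve
\begin{equation}\label{ode}
\dot F_s=(\Xi\circ\Phi_{-s})F_s,\qquad \dot b_s=(\Xi\circ\Phi_{-s})b_s+(\partial_3\varphi\circ\Phi_{-s})\mathbf e,
\end{equation}
with $F_0=I$ and $b_0=0$.
\end{Lemma}

\begin{proof}
We have
$$i[P_j,g_\varphi]=\partial_j\varphi+\sum_k(\partial_j\xi_k)P_k+i\sum_k\xi_k[P_j,P_k].$$
Since $[P_1,P_2]=-i$ and $P_3$ commutes with $P_1$ and $P_2$, the last term is $\xi_2=-\partial_1\varphi$ for $j=1$, is $-\xi_1=-\partial_2\varphi$ for $j=2$, and is zero for $j=3$. This proves the first formula.

By \eqref{group}, $u_{-s}Pu_s$ is a first order differential operator with smooth coefficients, so it has the form $F_sP+b_s$. Its derivative in $s$ is $u_{-s}\,i[P,g_\varphi]\,u_s$, which gives \eqref{ode}.
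\end{proof}

Put $H^\varphi_s(\psi)=H(\Gamma(u_s)\psi)$ for $\psi\in\DD_N$. By the lemma,
\begin{equation}\label{Hs}
\begin{aligned}
H^\varphi_s(\psi)={}&\sum_j\int|F_s(x^j)P^j\psi+b_s(x^j)\psi|^2\\
&+\int\Big(\sum_jU(\Phi_{-s}x^j)+\sum_{i<j}V(\Phi_{-s}x^i-\Phi_{-s}x^j)\Big)|\psi|^2 .
\end{aligned}
\end{equation}
The coefficients are $C^2$ in $s$, uniformly in the positions. Thus $s\mapsto H^\varphi_s$ is a $C^2$ curve in the Banach space of bounded forms on $\DD_N$. Its derivative $J_\varphi$ at $s=0$ is a symmetric form which, by \eqref{ode} and \eqref{Hs}, depends linearly on $\varphi$.

\begin{Definition}
Let
$$\omega_\varphi=|\nabla\xi|^2+|\partial_3\varphi|^2+|\xi|\big(|\nabla^2\xi|+|\nabla\partial_3\varphi|\big)+|(\xi\cdot\nabla)^2U|,$$
and let $\omega_Q(\varphi)$ be the supremum of $\omega_\varphi$ over $\{x:\dist(x,Q)\le r_0+1\}$. The \emph{cost} of $\varphi$ is $\mathcal C(\varphi)=\sum_Q\omega_Q(\varphi)$.
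\end{Definition}

\begin{Proposition}\label{second}
Suppose that $|\xi|\le1$ and $\omega_Q(\varphi)\le1$ for all $Q$. Then for $\psi\in\DD_N$,
\begin{gather}
|J_\varphi(\psi)|\le C\max_Q\omega_Q(\varphi)^{1/2}\,T(\psi)+C'\|\psi\|^2,\label{first}\\
(H+J_\varphi)(\Gamma(u_{-1})\psi)\ge H(\psi)-C_2\sum_Q\omega_Q(\varphi)K_Q(\psi).\label{taylor}
\end{gather}
Here $C$ and $C_2$ depend only on $V$, while $C'$ may depend on $N$, $\varphi$ and $U$.
\end{Proposition}

\begin{proof}
Write $\omega_Q=\omega_Q(\varphi)$, and let $|s|\le1$ and $x\in Q$. The point $\Phi_{-s}x$ lies within distance $1$ of $x$. So the coefficients in \eqref{ode} are $O(\omega_Q^{1/2})$ at $x$. Their $s$-derivatives are obtained by applying $-\xi\cdot\nabla$, and are $O(\omega_Q)$. It follows that, at $x$,
$$|F_s|+|b_s|\le C,\qquad|\dot F_s|+|\dot b_s|\le C\omega_Q^{1/2},\qquad|\ddot F_s|+|\ddot b_s|\le C\omega_Q .$$
This gives \eqref{first}, since the potential terms in \eqref{Hs} have bounded derivatives. It also shows that, for $x^j\in Q$, the second derivative of the $j$th kinetic integrand is at most $C\omega_Q(|P^j\psi|^2+|\psi|^2)$ in modulus. The second derivative of $U(\Phi_{-s}x)$ is at most $\omega_Q$ in modulus.

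For the interaction, let $x'\in Q'$ and $y_s=\Phi_{-s}x-\Phi_{-s}x'$. Only the case $|y_s|\le r_0$ contributes. Then $|x-x'|\le r_0+2$, and the segment joining $\Phi_{-s}x$ to $\Phi_{-s}x'$ is within distance $r_0+1$ of both $Q$ and $Q'$. Up to sign, $\dot y_s$ and $\ddot y_s$ are the increments of $\xi$ and of $(\xi\cdot\nabla)\xi$ along this segment. Hence $|\dot y_s|^2+|\ddot y_s|\le C\min\{\omega_Q,\omega_{Q'}\}$, and the same bound holds for the second derivative of $V(y_s)$. Summing over pairs gives at most $C\sum_Q\omega_Qn_Q^2$. Since $n_Q\le n_Q^2$, we have shown that
$$\Big|\frac{d^2}{ds^2}H^\varphi_s(\psi)\Big|\le C\sum_Q\omega_QK_Q(\psi),\qquad|s|\le1 .$$

By the group property, the left side of \eqref{taylor} is the value of $H^\varphi_s(\psi)+\frac d{ds}H^\varphi_s(\psi)$ at $s=-1$. Taylor's formula for $H^\varphi_0(\psi)$ about $s=-1$ now gives \eqref{taylor}.
\end{proof}

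We call $\varphi_1,\dots,\varphi_k$ \emph{separated} if the sets $S_j=\supp\nabla\varphi_j$ are at mutual distances greater than $r_0$.

\begin{Proposition}\label{add}
Let $\varphi_1,\dots,\varphi_k$ be separated, and let $\varphi=\sum_jt_j\varphi_j$ with $t_j\in\R$. Then $\omega_Q(\varphi)\le\max_jt_j^2\,\omega_Q(\varphi_j)$, and
$$H^\varphi_1=H+\sum_jw_j(t_j),\qquad\text{where } w_j(s)=H^{\varphi_j}_s-H .$$
\end{Proposition}

\begin{proof}
Near $S_j$ the derivatives of $\varphi$ are those of $t_j\varphi_j$, and outside $\bigcup_jS_j$ they vanish. This gives the first assertion. It also shows that each $S_j$ is invariant under the flow, and that on $S_j$ the quantities $\Phi_{-1},F_1,b_1$ are those of $\varphi_j$ at time $t_j$. Elsewhere they are trivial.

Consider the terms of \eqref{Hs} at a fixed configuration. A one particle term is changed by at most one $t_j$. So is a pair term, unless the two particles lie in different sets $S_i$ and $S_j$. In that case the term vanishes for all $t$.
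\end{proof}

\section{Decay of correlations}\label{sec4}

The main step is to show that each separated function of small cost halves the correlation.

\begin{Proposition}\label{key}
There is a constant $\kappa>0$ with the following property. Let $\varphi_1,\dots,\varphi_k\in C_c^\infty(\BB)$ be separated and equal to $1$ in a neighbourhood of $\{|x-x_0|\le r\}$. Suppose that
$$|\nabla\varphi_j|\le\tfrac14,\qquad\mathcal C(\varphi_j)\le\kappa/\beta\qquad(1\le j\le k).$$
Then $|\langle O\rangle|\le2^{-k}\|O\|$ for every $O$ with charge $q\ne0$ relative to $\BB$.
\end{Proposition}

\begin{proof}
Fix $N$. Let $O_N$ be the compression of $O$ to the $N$ particle space, and put
$$\Theta_N(w)=\Tr\big(O_Ne^{-\beta(H_N+w)}\big).$$
By Lemma \ref{trace}, $\Theta_N$ is holomorphic on an open set $\mathcal O$ of forms containing $0$.

Let $\varphi=\sum_jt_j\varphi_j$, and let $u_s$ be its group. The unitary $u_1$ is as in Definition \ref{charge}, with $\theta=\sum_jt_j$. The form $H^\varphi_1$ is that of $\Gamma(u_1)^*H_N\Gamma(u_1)$. So Proposition \ref{add} and cyclicity of the trace give, for small real $t$,
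$$\Theta_N\Big(\sum_jw_j(t_j)\Big)=e^{iq(t_1+\dots+t_k)}\,\Theta_N(0).$$
Differentiate once in each $t_j$ at $t=0$. Since $w_j$ depends on $t_j$ alone, only the first derivatives $w_j'(0)=J_{\varphi_j}$ appear. Thus
\begin{equation}\label{mixed}
(iq)^k\,\Theta_N(0)=\frac{\partial^k}{\partial\zeta_1\cdots\partial\zeta_k}\,\Theta_N\Big(\sum_j\zeta_jJ_{\varphi_j}\Big)\Big|_{\zeta=0}.
\end{equation}

Let $\zeta\in\C^k$ with $|\zeta_j|\le4$. Then $\sum_j\zeta_jJ_{\varphi_j}=J_{\varphi'}+iJ_{\varphi''}$, where $\varphi'=\sum_j(\re\zeta_j)\varphi_j$ and $\varphi''=\sum_j(\im\zeta_j)\varphi_j$. Both functions have gradient at most $1$. By Proposition \ref{add}, their numbers $\omega_Q$ are at most
$$16\max_j\omega_Q(\varphi_j)\le16\kappa/\beta_0 .$$
For small $\kappa$, Proposition \ref{second} therefore applies to them, and \eqref{first} shows that $\sum_j\zeta_jJ_{\varphi_j}\in\mathcal O$. The family
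$$\eps_Q=16\,C_2\max_j\omega_Q(\varphi_j)$$
is admissible for small $\kappa$, and depends neither on $\zeta$ nor on $N$. By \eqref{taylor}, $H_N+J_{\varphi'}$ is unitarily equivalent to an operator bounded below by the $N$ particle part $H_{\eps,N}$ of $H_\eps$. Lemma \ref{trace} and the min-max principle yield
$$\Big|\Theta_N\Big(\sum_j\zeta_jJ_{\varphi_j}\Big)\Big|\le\|O\|\Tr e^{-\beta(H_N+J_{\varphi'})}\le\|O\|\Tr e^{-\beta H_{\eps,N}} .$$

Apply Cauchy's estimate on the polydisc of radius $4$ to \eqref{mixed}, use $|q|\ge1$, and sum over $N$. Since $\beta\sum_Q\eps_Q\le16C_2\kappa k$, inequality \eqref{loc2} gives
$$|\Tr(Oe^{-\beta H})|\le4^{-k}\|O\|Z_\eps\le4^{-k}e^{16C_1C_2\kappa k}\|O\|Z .$$
It remains to require $16C_1C_2\kappa\le\log2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Use coordinates centred at $x_0$. Fix a smooth function $\eta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[3/2,\infty)$.

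\emph{The case $d=3$.} Let $\varrho=(|z|^4+x_3^2)^{1/4}$ and $\phi_i=\eta(2^{-i}\varrho)$. If $2^{i+1}\le R$, then $\phi_i\in C_c^\infty(\BB)$. By homogeneity,
$$|\partial^\alpha\phi_i|\le C_\alpha2^{-i(\alpha_1+\alpha_2+2\alpha_3)} .$$
Since $\xi_3=0$, we also have
\begin{equation}\label{Uterm}
|(\xi\cdot\nabla)^2U|\le C\big(|\xi|^2|\nabla_z^2U|+|\xi||\nabla\xi||\nabla_zU|\big).
\end{equation}
With \eqref{slow}, these bounds give $\omega_{\phi_i}\le C2^{-4i}$. At most $C2^{4i}$ cells lie within distance $r_0+1$ of $\supp\phi_i$. Hence $\mathcal C(\phi_i)\le C$, uniformly in $i$.

The gradient of $\phi_i$ is supported in $\{2^i\le\varrho\le\frac32\,2^i\}$, and $|\nabla\varrho|\le2$ where $\varrho\ge1$. So there is a constant $i_0$ such that the $\phi_i$ with $i>i_0$ are separated, equal $1$ near $\{|x|\le r\}$, and satisfy $|\nabla\phi_i|\le\frac14$. Average them in blocks of length $\ell$:
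$$\varphi_j=\frac1\ell\sum_{i=i_0+(j-1)\ell+1}^{i_0+j\ell}\phi_i,\qquad1\le j\le k=\Big\lfloor\frac{\log_2R-1-i_0}\ell\Big\rfloor .$$
By Proposition \ref{add}, $\mathcal C(\varphi_j)\le C/\ell$. This is at most $\kappa/\beta$ for some integer $\ell\le C\beta$. Proposition \ref{key} gives
$$|\langle O\rangle|\le2^{-k}\|O\|\le2^{i_0+2}R^{-1/\ell}\|O\| .$$
If $k\le0$, the same inequality is trivial.

\emph{The case $d=2$.} We may assume $R>2r$. Let $\ell=C_3(\beta R)^{1/3}$, with $C_3$ a large constant, and put
$$\varphi_j=\eta\Big(1+\frac{|z|-R/2-(j-1)\ell}\ell\Big),\qquad1\le j\le k=\Big\lfloor\frac R{2\ell}\Big\rfloor .$$
We may assume $k\ge1$, so that $\ell\le R/2$. The gradients are supported in annuli of width $\ell/2$, which are at distance at least $\ell/2$ from one another. We have $|\partial^\alpha\varphi_j|\le C_\alpha\ell^{-|\alpha|}$, and so $\omega_{\varphi_j}\le C\ell^{-4}$ by \eqref{Uterm} and \eqref{slow}. At most $CR\ell$ cells contribute to the cost. Thus
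$$\mathcal C(\varphi_j)\le CR\ell^{-3}=\frac C{C_3^3\beta}.$$
For large $C_3$ all hypotheses of Proposition \ref{key} hold, and $2^{-k}\le2\exp(-c(R^2/\beta)^{1/3})$.
\end{proof}

To pass to the canonical ensemble we bound the free energy needed to add one particle. Write $Z_N=\Tr e^{-\beta H_N}$, and let $\langle\cdot\rangle_N$ be the canonical state.

\begin{Proposition}\label{insert}
For bosons in $\Omega=(0,\Lambda)^3$ with $\Lambda\in\mathbb N$, suppose that $|U|\le\mu_0$ and $\beta\ge\beta_0$. There is a constant $\mu_1>0$, depending also on $\rho$, such that
$$Z_{N-1}\le\tfrac12e^{\beta\mu_1}Z_N\qquad(1\le N\le\rho|\Omega|).$$
\end{Proposition}

\begin{proof}
In this proof constants may depend on $\rho$. Fix a smooth unit vector $g$ with compact support in $(-\frac12,\frac12)^3$. For each of the $|\Omega|$ cells of $\Omega$, with centre $x_Q$, put $g_Q=e^{iA(x_Q)\cdot x}g(x-x_Q)$. The norms $\|Pg_Q\|$ and $\|P^2g_Q\|$ do not depend on $Q$.

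We first show that
\begin{equation}\label{glob}
\sum_Q\langle n_Q^2\rangle_N\le C|\Omega|\qquad(N\le\rho|\Omega|).
\end{equation}
A trial state with at most $\rho+1$ particles in each $g_Q$ gives $Z_N\ge e^{-C\beta|\Omega|}$. On the other hand $H_N\ge T-CN$, so by \eqref{heat},
$$\Tr e^{-\beta H_N/2}\le e^{C\beta N}\prod_l\big(1-e^{-\beta(\lambda_l+1)/2}\big)^{-1}\le e^{C\beta|\Omega|}.$$
By Jensen's inequality, $e^{\beta\langle H_N\rangle_N/2}\le Z_N^{-1}\Tr e^{-\beta H_N/2}$. Hence $\langle H_N\rangle_N\le C|\Omega|$, and \eqref{glob} follows from \eqref{ss}.

Now let $\psi$ be a unit eigenvector of $H_{N-1}$ with eigenvalue $E$, and put $\phi=a^*(g_Q)\psi$. Then $\|\phi\|\ge1$. On the full tensor product,
$$(H_N-E)(g_Q\otimes\psi)=\Psi:=\Big(P^2+U+\sum_jV(\cdot-x^j)\Big)g_Q\cdot\psi ,$$
and $\Psi$ vanishes unless the added particle lies in $Q$. Since $\phi$ is $\sqrt N$ times the symmetrization of $g_Q\otimes\psi$,
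$$(\phi,(H_N-E)\phi)=\sqrt N(\phi,\Psi)\le\|n_Q^{1/2}\phi\|\,\|\Psi\|\le\|(n_Q+1)\psi\|\,\|\Psi\| .$$
The right side is at most $D_Q(\psi)=C(1+\sum_{Q'}\|n_{Q'}\psi\|^2)$, where $Q'$ runs over the cells within distance $r_0$ of $Q$. By \eqref{glob} there is a constant $\lambda$ with $\sum_Q\langle D_Q\rangle_{N-1}\le\lambda|\Omega|$. Convexity of the exponential gives
$$(\phi,e^{-\beta H_N}\phi)\ge e^{-\beta(E+\lambda)}\big(1+\beta\lambda-\beta D_Q(\psi)\big).$$
Sum over $Q$ and over an eigenbasis of $H_{N-1}$. As $\sum_Qa^*(g_Q)a(g_Q)\le N$, we get $NZ_N\ge e^{-\beta\lambda}|\Omega|Z_{N-1}$. Choose $\mu_1>0$ with $e^{\beta\mu_1}\ge2\rho e^{\beta\lambda}$ for all $\beta\ge\beta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(i) Let $f$ and $g$ be unit vectors supported in $Q$ and $Q'$. Put $n_f=a^*(f)a(f)$ and, for $m>0$, let $\tilde a(f)=a(f)1_{\{n_f\le m\}}$. Define $\tilde a(g)$ in the same way. The operator $\tilde a(f)^*\tilde a(g)$ has charge $1$ and norm at most $m$.

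The operators $n_f\le n_Q$ commute. So \eqref{loc1} gives $\langle n_f\rangle\le C_1$ and
$$\big\langle(a(f)-\tilde a(f))^*(a(f)-\tilde a(f))\big\rangle=\langle n_f1_{\{n_f>m\}}\rangle\le C_1/m,$$
and likewise for $g$. By the Cauchy--Schwarz inequality and Theorem \ref{thm1},
$$|\langle a^*(f)a(g)\rangle|\le Cm\,\delta(R)+Cm^{-1/2}.$$
Take $m=\delta(R)^{-2/3}$.

(ii) For all pairs of cells, $\|1_{Q'}\gamma1_Q\|^2\le\langle n_Q\rangle\langle n_{Q'}\rangle\le C$. Let $R=\Lambda^{1/4}$. Condition \eqref{slow} holds at the centre of every cell at distance more than $3\sqrt\Lambda$ from $\partial\Omega$, and hence for all but $C\Lambda^{5/2}$ cells. For each such cell $Q$, part (i) applies to all but $CR^4=C\Lambda$ cells $Q'$. Therefore
$$\|\gamma\|^2\le\sum_{Q,Q'}\|1_{Q'}\gamma1_Q\|^2\le C\Lambda^6\big(\Lambda^{-1/2}+\Lambda^{-2}+\Lambda^{-c/(6\beta)}\big).$$
Since $\beta\ge\beta_0$, this is the asserted bound after a change of $c$.

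For the canonical state with $N_1\le\rho|\Omega|$ particles, replace $U$ by $U-\mu_1$. This does not change the state. By Proposition \ref{insert}, we now have $Z_{N-1}\le Z_N/2$ for $N\le N_1$, so $\sum_{N\le N_1}Z_N\le2Z_{N_1}$. Apply \eqref{loc1} and Theorem \ref{thm1} with traces restricted to $N\le N_1$. The compression of $O$ to the $N_1$ particle space has the same charge as $O$, and $K_Q\ge0$. Hence both results hold for $\langle\cdot\rangle_{N_1}$ with doubled bounds. The preceding argument used nothing else.
\end{proof}

\section{Appendix}

Here we prove the trace lemma used in Proposition \ref{key}. Its matrix version is \cite[Theorem IX.3.1]{Bh}, and an inequality of the same kind underlies \cite{KT}. Fix $N$. Let $\mathcal O$ be the set of bounded sesquilinear forms $w$ on $\DD_N$ such that
$$|w(\psi)|\le\theta\,T(\psi)+C\|\psi\|^2$$
for some $\theta<1$ and some $C$, both depending on $w$. This is an open subset of the Banach space of bounded forms.

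\begin{Lemma}\label{trace}
For $w\in\mathcal O$, the form $H_N+w$ defines an $m$-sectorial operator, and
\begin{equation}\label{tr}
\big\|e^{-\beta(H_N+w)}\big\|_1\le\Tr e^{-\beta(H_N+\re w)}<\infty,
\end{equation}
where $\|\cdot\|_1$ is the trace norm. For every bounded $O$, the function $w\mapsto\Tr(Oe^{-\beta(H_N+w)})$ is holomorphic on $\mathcal O$.
\end{Lemma}

\begin{proof}
The form is closed and sectorial. The associated operator $X$ therefore generates a holomorphic semigroup, which depends holomorphically on $w$, in operator norm, along complex lines \cite[Sections VI.2, VII.4 and IX.2]{Ka}. For $s>0$, the operator $e^{-sX}$ maps into $\DD_N$ and is compact. Let $E_1\le E_2\le\cdots$ be the eigenvalues of $H_N+\re w$. This operator is bounded below by $(1-\theta)T-C$, so $\sum_ie^{-\beta E_i}$ is finite by \eqref{heat}, locally uniformly in $w$.

Let $f_1,\dots,f_l$ be orthonormal, and let $G(s)$ be the Gram determinant of the vectors $e^{-sX}f_i$. If $G$ vanishes at some time, it vanishes at all later times. While $s>0$ and $G(s)>0$, choose an orthonormal basis $h_1,\dots,h_l$ of the span of these vectors. By the min-max principle,
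$$\frac d{ds}\log G(s)=-2\sum_{i=1}^l\re(h_i,Xh_i)\le-2(E_1+\dots+E_l).$$
Taking the supremum over the $f_i$, we see that the singular values $\sigma_i$ of $e^{-\beta X}$ satisfy
$$\sigma_1\cdots\sigma_l\le e^{-\beta E_1}\cdots e^{-\beta E_l}\qquad(l\ge1).$$
Weak majorization of the logarithms implies weak majorization \cite[Section II.3]{Bh}. This proves \eqref{tr}.

Finally, let $\Pi_l$ be finite rank projections increasing to the identity. The functions $\Tr(\Pi_lOe^{-\beta(H_N+w)})$ are holomorphic on complex lines, are locally uniformly bounded by \eqref{tr}, and converge pointwise. By Vitali's theorem their limit is holomorphic on complex lines. Being locally bounded, it is holomorphic on $\mathcal O$.
\end{proof}

\end{document}
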